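\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\DeclareMathOperator{\HP}{HP}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\mult}{mult}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
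\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\gitquo}{/\!/}

\title[Poisson traces on quiver varieties]{Poisson traces on Nakajima quiver varieties and the Etingof--Schedler conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove the conjecture of Etingof and Schedler that the Poisson traces on an affine variety are counted by the middle cohomology of a symplectic resolution. Using subgeneric deformations, we show that every wild quiver without loops gives counterexamples, and that the discrepancy is unbounded.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Poisson traces and symplectic resolutions}
All schemes are over $\CC$, and cohomology has complex coefficients.

\begin{definition}
The \emph{zeroth Poisson homology} of an affine Poisson scheme $X$ is the quotient
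\[\HP_0(X)=\CC[X]/\{\CC[X],\CC[X]\}\]
by the linear span of all brackets. A linear function on it is a \emph{Poisson trace}.
\end{definition}

\begin{definition}
A \emph{symplectic resolution} of a normal affine Poisson variety $X$ is a projective birational Poisson morphism $\rho:Y\to X$ with $Y$ smooth and symplectic. It is \emph{conical} if it is equivariant for an action of $\CC^*$ that contracts $X$ to a point and scales the symplectic form with positive weight.
\end{definition}

For a smooth variety $Z$ of complex dimension $d$, put $b(Z)=\dim H^d(Z)$. If $Z$ is affine with symplectic form $\omega$, then $f\mapsto[f\omega^{d/2}]$ identifies $\HP_0(Z)$ with $H^d(Z)$. In that case
\begin{equation}\label{smooth}
\dim\HP_0(Z)=b(Z).
\end{equation}
Etingof and Schedler proposed the following extension to singular varieties.

\begin{conjecture}[{\cite[Conjecture 1.3.1(a)]{ES14}; see also \cite[Section 6]{ES18}}]\label{conj}
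If $Y\to X$ is a symplectic resolution, then $\dim\HP_0(X)=b(Y)$.
\end{conjecture}

They also stated two stronger forms. One identifies the Poisson--de Rham homology of $X$ with the cohomology of $Y$. The other identifies the $D$-module $M(X)$ of \cite{ES10} with the direct image of the canonical sheaf of $Y$. Each implies Conjecture \ref{conj}.

By \cite{Kal}, a variety $X$ with a symplectic resolution has finitely many symplectic leaves, and $2\dim\rho^{-1}(x)\le\codim\cL$ for $x$ in a leaf $\cL$. The leaf is called \emph{relevant} if equality holds.

\subsection{Quiver varieties}\label{intro quiver}
Let $Q$ be a finite quiver, possibly with loops, with vertex set $Q_0$ and arrow set $Q_1$. An arrow $a$ goes from $t(a)$ to $h(a)$. The standard basis of $\ZZ^{Q_0}$ consists of the simple roots $\alpha_i$. Put
\[(u,u')=2\,u\cdot u'-\sum_{a\in Q_1}\bigl(u_{t(a)}u'_{h(a)}+u_{h(a)}u'_{t(a)}\bigr),\qquad p(u)=1-\tfrac12(u,u).\]
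A connected quiver is \emph{wild} if it is neither Dynkin nor extended Dynkin. The quiver with one vertex and one loop counts as extended Dynkin.

Given $v,w\in\ZZ_{\ge0}^{Q_0}$, choose spaces $V_i,W_i$ of dimensions $v_i,w_i$ and set
\[R=\bigoplus_{a\in Q_1}\Hom(V_{t(a)},V_{h(a)})\oplus\bigoplus_{i\in Q_0}\Hom(V_i,W_i),\qquad G=\prod_{i\in Q_0}\GL(V_i).\]
We write points of $T^*R$ as $(x,y,\phi,\psi)$, with $(x,\phi)\in R$ and $(y,\psi)\in R^*$. The moment map is $\mu=[x,y]-\psi\phi$. Identify $\fp=\CC^{Q_0}$ with the centre of the Lie algebra of $G$.

We always use the stability condition $\theta=(1,\dots,1)$. A point is semistable if $\ker\phi$ contains no nonzero graded subspace preserved by $x$ and $y$, and $G$ acts freely on such points. For $\lambda\in\fp$, the quiver varieties of \cite{Nak94,Nak98} are
\[\M^\theta_\lambda(v,w)=\mu^{-1}(\lambda)^{ss}/G,\qquad \M^0_\lambda(v,w)=\mu^{-1}(\lambda)\gitquo G.\]
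The first is smooth and symplectic, and has a projective Poisson morphism $\rho$ to the second. Replacing $\mu^{-1}(\lambda)$ by $\mu^{-1}(\fp)$ gives families $\M^\theta_\fp(v,w)\to\M^0_\fp(v,w)$ over $\fp$, of which the first is smooth. Dilation of $T^*R$ contracts $\M_0^0(v,w)$ to a point $0$. We call $\rho^{-1}(0)$ the \emph{central fibre}.

If $Q$ has no loops, it defines a symmetric Kac--Moody algebra. We write $\mult(\beta)$ for the multiplicity of a root $\beta$. We write $m_w(v)$ for the multiplicity of the weight $\Lambda_w-\sum v_i\alpha_i$ in the irreducible module with highest weight $\Lambda_w=\sum w_i\varpi_i$.

\subsection{Poisson traces on quiver varieties}
Our aim is to show that Conjecture \ref{conj} is false. We first list the main cases in which it has been proved:
\begin{itemize}
\item Kleinian singularities \cite{AL} and their symmetric powers \cite{ES12};
\item nilpotent cones and their Slodowy slices \cite{ESW};
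\item symmetric powers of smooth symplectic surfaces \cite{ES14};
\item hypertoric varieties \cite{Pr,PS}.
\end{itemize}
For every conical resolution, a generic deformation gives $\dim\HP_0(X)\ge b(Y)$; see \cite[Section 6]{ES18}. We know of no earlier example in which the inequality is strict.

\begin{theorem}\label{main}
Conjecture \ref{conj} and both of its stronger forms are false. More precisely:
\begin{enumerate}
\item There is a conical symplectic resolution $Y\to X$ of dimension $8$ with $\HP_0(X)\neq0$ and $b(Y)=0$. The variety $Y$ has a Hamiltonian torus action with four fixed points.
\item Let $Q$ be any wild quiver without loops. For every $w\ne0$ there are infinitely many $v$ such that $\M_0^\theta(v,w)\to\M_0^0(v,w)$ is a conical symplectic resolution and
\[\dim\HP_0(\M_0^0(v,w))>b(\M_0^\theta(v,w)).\]
The difference between the two sides is unbounded as $v$ and $w$ vary.
\item There is a counterexample in which every symplectic leaf is relevant, and the symplectic form has weight one for a contracting $\CC^*$-action.
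\item In the examples of (2) and (3), a general quantization $\cA_\lambda$ of $X=\M_0^0(v,w)$ satisfies $\dim\cA_\lambda/[\cA_\lambda,\cA_\lambda]<\dim\HP_0(X)$.
\end{enumerate}
\end{theorem}

The four parts are Proposition \ref{eight}, Corollary \ref{wild}, Proposition \ref{all relevant} and Corollary \ref{quantum}. The last three rest on an explicit lower bound, Theorem \ref{bound}.

In part (1) the extra trace is evaluation at a point leaf that is not relevant. Parts (2) and (3) need a different mechanism, because the central fibre is Lagrangian when $Q$ has no loops. For these we use the idea of Wu \cite{Wu}, who computes Namikawa--Weyl groups by moving to a \emph{subgeneric} parameter $\lambda$, orthogonal to just one root $\beta$ up to scalars. The leaves of $\M^0_\lambda(v,w)$ can then be read off from the string of roots in the direction $\beta$, and the information is carried back to $\lambda=0$. Wu extracts the leaves of codimension $2$ from this string. We use the leaf of smallest dimension instead. When $(\beta,\beta)<0$ and the string is long enough, this leaf is not relevant, and it supports Poisson traces that do not extend to generic parameters.

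\subsection{Structure of the paper}
Section \ref{sec quiver} collects the facts on quiver varieties that we use. In Section \ref{sec relevant} we estimate the fibres of $\rho$ and give the example of dimension $8$. In Section \ref{sec smoothing} we show, for general Poisson families, that a closed leaf which is not relevant produces torsion in $\HP_0$. Section \ref{sec subgeneric} applies this at subgeneric parameters.

\section{Further facts on quiver varieties}\label{sec quiver}

\subsection{Simple representations}
Following \cite{CB01}, form $Q^\infty$ by adding to $Q$ a vertex $\infty$ and $w_i$ arrows from each $i$ to $\infty$. Put $\tilde v=\alpha_\infty+v$, and extend $\lambda$ to $\tilde\lambda$ by $\tilde\lambda_\infty=-\lambda\cdot v$. Then $\mu^{-1}(\lambda)$ is the space of $\tilde v$-dimensional representations of the deformed preprojective algebra $\Pi^{\tilde\lambda}$ of $Q^\infty$. The points of $\M_\lambda^0(v,w)$ are the isomorphism classes of semisimple ones. Simple representations are semistable. Let $\Sigma_{\tilde\lambda}$ be the set of dimension vectors of simple $\Pi^{\tilde\lambda}$-modules.

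\begin{theorem}[{\cite[Theorems 1.1, 1.2 and 8.1]{CB01}, \cite[Theorem 1.1]{CB03}}]\label{CB}
\leavevmode
\begin{enumerate}
\item A vector $u$ lies in $\Sigma_{\tilde\lambda}$ if and only if it is a positive root, $\tilde\lambda\cdot u=0$, and $p(u)>\sum p(u^j)$ whenever $u$ is a sum of two or more positive roots $u^j$ orthogonal to $\tilde\lambda$.
\item For such $u$, the scheme of $u$-dimensional representations is reduced and irreducible. Its affine quotient is normal of dimension $2p(u)$. If $\tilde v\in\Sigma_0$, then $\mu$ is flat.
\item Suppose that $u>0$ has connected support, that $(u,\alpha_i)\le0$ for all $i$, and that $u\notin\Sigma_0$. Then one of the following holds on the support of $u$.
\begin{enumerate}
\item[(I)] The quiver is extended Dynkin and $u$ is a proper multiple of its minimal imaginary root.
\item[(II)] Some edge disconnects the quiver, and $u$ equals $1$ at both its ends.
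\item[(III)] Some edge disconnects the quiver, $u$ equals $1$ at one end, and the component containing the other end is extended Dynkin.
\end{enumerate}
\end{enumerate}
\end{theorem}

\begin{assumption}\label{ass}
The vector $\tilde v$ lies in $\Sigma_0$.
\end{assumption}

Under this assumption $\tilde v\in\Sigma_{\tilde\lambda}$ for every $\lambda$. Since $\rho$ is an isomorphism over the simple representations, $\M_\lambda^\theta(v,w)\to\M^0_\lambda(v,w)$ is then a symplectic resolution of dimension $2p(\tilde v)$. It is conical for $\lambda=0$.

\begin{lemma}\label{sigma}
Assumption \ref{ass} holds in each of the following cases.
\begin{enumerate}
\item $w_i\ge2v_i$ for all $i$.
\item $Q$ is wild, $w\neq0$, and $v_i\ge2$ and $(v,\alpha_i)\le0$ for all $i\in Q_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Take $x=y=0$, $\phi_i$ injective and $\psi_i$ surjective, with $\psi_i\phi_i=0$. A subrepresentation that vanishes at $\infty$ lies in $\ker\phi$, and any other contains the image of $\psi$. So this representation is simple.

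(2) The support of $\tilde v$ is connected, $(\tilde v,\alpha_i)=(v,\alpha_i)-w_i\le0$, and $(\tilde v,\alpha_\infty)=2-w\cdot v\le0$. Exactly one coordinate of $\tilde v$ equals $1$, which excludes (I) and (II). In (III) the edge would have $\infty$ as an end. Since $Q$ is connected, the other component would be $Q$, which is not extended Dynkin.
\end{proof}

\subsection{Leaves and fibres}
Write a point $z\in\M^0_\lambda(v,w)$ as $S_0\oplus S_1^{\oplus n_1}\oplus\dots\oplus S_k^{\oplus n_k}$, where the $S_i$ are pairwise non-isomorphic simple modules and $S_0$ is nonzero at $\infty$. Put $v^i=\dim S_i$. The \emph{type} of $z$ is $\tau=(v^0,1;v^1,n_1;\dots;v^k,n_k)$. For distinct $i,j\geq1$ set
\[g_i=p(v^i),\qquad a_{ij}=-(v^i,v^j),\qquad r_i=-(v^0,v^i).\]
The \emph{slice quiver} has vertices $1,\dots,k$, with $g_i$ loops at $i$ and $a_{ij}$ arrows from $i$ to $j$ for $i<j$.

\begin{theorem}[{\cite[Theorem 1.3]{CB01}, \cite[Theorem 1.9]{BS}, \cite[Section 2.1.6]{BL}}]\label{slice}
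The symplectic leaves of $\M^0_\lambda(v,w)$ are the nonempty sets $\cL_\tau$ of points of a given type $\tau$. Each is smooth, connected and locally closed, of dimension $2\sum_{i=0}^kp(v^i)$. For $z\in\cL_\tau$, the fibre $\rho^{-1}(z)$ is isomorphic to the central fibre for the slice quiver with dimension vector $(n_i)$ and framing $(r_i)$.
\end{theorem}

Expanding $p(v^0+\sum n_iv^i)$, we find under Assumption \ref{ass} that
\begin{equation}\label{codim}
\tfrac12\codim\cL_\tau=\sum_{1\le i<j\le k}a_{ij}n_in_j+\sum_{i=1}^k\bigl(g_i(n_i^2-1)+r_in_i-n_i^2\bigr).
\end{equation}

\subsection{Middle cohomology}
\begin{theorem}\label{betti}
Suppose that $Q$ has no loops.
\begin{enumerate}
\item \textup{(\cite{Nak94}, \cite[Theorem 10.2]{Nak98})} The varieties $\M^\theta_\lambda(v,w)$, $\lambda\in\fp$, are diffeomorphic, and the central fibre is Lagrangian. One has $b(\M^\theta_\lambda(v,w))=m_w(v)$, and this number is positive if the variety is nonempty.
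\item \textup{(\cite{CBV})} Let $\beta$ be an indivisible positive root. Let $\lambda\in\ZZ^{Q_0}$ satisfy $\lambda\cdot\beta=0$ and $\lambda\cdot u\neq0$ for $0<u<\beta$. Then $\M^0_\lambda(\beta,0)$ is smooth and $b(\M^0_\lambda(\beta,0))=\mult(\beta)$.
\end{enumerate}
\end{theorem}

\subsection{Poisson homology of the family}
Call $\lambda$ \emph{generic} if $\lambda\cdot u\ne0$ for all integer vectors $0<u\le v$. For such $\lambda$ every point of $\mu^{-1}(\lambda)$ is simple, since a composition factor vanishing at $\infty$ has dimension vector orthogonal to $\lambda$. Hence $\M^\theta_\fp(v,w)\to\M^0_\fp(v,w)$ is an isomorphism over the generic parameters.

\begin{lemma}\label{family}
Under Assumption \ref{ass}, the $\CC[\fp]$-module $\HP_0(\M_\fp^0(v,w))$ is finitely generated. Its fibre at $\lambda$ is $\HP_0(\M^0_\lambda(v,w))$, and
\[\dim\HP_0(\M^0_\lambda(v,w))\le\dim\HP_0(\M^0_0(v,w)).\]
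\end{lemma}
\begin{proof}
The bracket is $\CC[\fp]$-linear and taking $G$-invariants is exact, which gives the description of the fibres. The fibre at $0$ has finite dimension $e$, because $\HP_0$ of an affine Poisson variety with finitely many leaves is finite-dimensional \cite{ES10}. Dilation grades the module in nonnegative degrees, with $\fp^*$ in degree $2$. By the graded Nakayama lemma, the module is generated by $e$ elements.
\end{proof}

\section{Relevant leaves}\label{sec relevant}
Assumption \ref{ass} is in force in this section.

\subsection{Dimensions of fibres}
Fix $g\ge1$. Let $\cN_n$ be the variety of tuples $(x_1,y_1,\dots,x_g,y_g)$ of $n\times n$ matrices such that $\sum_a[x_a,y_a]=0$ and all words of length $n$ in the matrices vanish. The following estimate is proved at the end of the section.

\begin{lemma}\label{nil}
For $n\ge1$ we have $\dim\cN_n\le g(n^2-1)-(g-1)(n-1)$.
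\end{lemma}

\begin{proposition}\label{relevance}
Let $\cL_\tau$ be a leaf of $\M^0_\lambda(v,w)$.
\begin{enumerate}
\item If $\tau=(v^0,1;v^1,n)$ with $p(v^1)\ge2$ and $n\ge2$, then $\cL_\tau$ is not relevant.
\item Suppose that for each $i\ge1$ we have $r_i\ge n_i$, and either $n_i=1$ or $g_i\le1$. Then $\cL_\tau$ is relevant.
\end{enumerate}
\end{proposition}
\begin{proof}
By Theorem \ref{slice} we must estimate the central fibre $F$ for the slice quiver.

(1) Write $g=g_1$ and $r=r_1$. At a point of $F$ all invariants of positive degree vanish. So the loops form a point of $\cN_n$, and $\phi f\psi=0$ for every word $f$ in the loops. The subspace generated by the image of $\psi$ thus lies in $\ker\phi$, and semistability gives $\psi=0$. As $\GL_n$ acts freely, Lemma \ref{nil} and \eqref{codim} give
\[\dim F\le\dim\cN_n+rn-n^2\le\tfrac12\codim\cL_\tau-(g-1)(n-1).\]

(2) Consider the following representations of the doubled slice quiver.
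\begin{itemize}
\item For an arrow $a$ that is not a loop, $x_a$ is arbitrary and $y_a=0$.
\item At a vertex with $n_i=1$, all loops are zero.
\item At a vertex with $n_i>1$ and one loop $a$, the matrix $x_a$ is regular nilpotent and $y_a$ is a polynomial in $x_a$ without constant term.
\item Each $\phi_i$ is injective, and $\psi=0$.
\end{itemize}
They satisfy $\mu=0$ and are semistable. All sufficiently long paths act by zero, so they define points of $F$. In every case the loops at $i$ depend on $g_i(n_i^2-1)$ parameters. After dividing by $\prod\GL_{n_i}$, we obtain a subset of $F$ whose dimension is the right side of \eqref{codim}.
\end{proof}

\subsection{An example of dimension eight}
Let $Q$ have one vertex and two loops, and take $v=2$, $w=1$. These data appear in \cite[Example 4.8(4)]{Wu}, where they illustrate one kind of codimension $2$ leaf. Lemma \ref{sigma}(2) applies, and $p(\tilde v)=6$. The moment map does not involve the scalar parts of the four loops, so
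\[\M_0^\theta(2,1)=Y\times\CC^4,\qquad\M^0_0(2,1)=X\times\CC^4.\]
Here $Y$ and $X$ are the corresponding reductions of
\[U=(\mathfrak{sl}(V)\otimes\CC^4)\oplus V^*\oplus V,\qquad V=\CC^2.\]
Thus $\rho:Y\to X$ is a conical symplectic resolution of dimension $8$. The torus $T=(\CC^*)^2$ acts on it in a Hamiltonian way by $(x_a,y_a)\mapsto(t_ax_a,t_a^{-1}y_a)$.

\begin{proposition}\label{eight}
We have $\HP_0(X)\neq0$ and $H^*(Y)\cong H^*(\PP^3)$. In particular $b(Y)=0$. The set $Y^T$ consists of four points.
\end{proposition}
\begin{proof}
There are no nonzero invariant linear functions on $U$, so $\CC[X]$ vanishes in degree $1$. The bracket has degree $-2$ and kills constants. All brackets therefore lie in degrees at least $2$, and evaluation at $0$ is a nonzero Poisson trace.

As in the proof of Proposition \ref{relevance}(1), a point of $\rho^{-1}(0)$ has $\psi=0$ and loops in $\cN_2$. So the loops are $(c_1e,\dots,c_4e)$ for a nonzero nilpotent matrix $e$. Semistability says that $c\ne0$ and that $\phi,\phi e$ is a basis of $V^*$. Such pairs $(e,\phi)$ form one free $\GL(V)$-orbit, and the loops determine $(c,e)$ up to rescaling. Hence there is a $T$-equivariant bijective morphism $\PP^3\to\rho^{-1}(0)$. Since $\rho$ is proper and $X$ is contracted to $0$, we get $H^*(Y)\cong H^*(\rho^{-1}(0))\cong H^*(\PP^3)$.

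Every component of $Y^T$ is closed and stable under dilation, so it contains one of the four fixed points in $\PP^3$. At such a point $T$ acts on $V$ with weights $0$ and $\chi$, where $\pm\chi$ are two of the weights of $\CC^4$. The tangent space has class $U-2\,\mathfrak{gl}(V)$ in the representation ring of $T$. The zero weight occurs in it $2+1+1-4=0$ times, so the fixed point is isolated.
\end{proof}

It remains to prove Lemma \ref{nil}. The method is that of \cite[Section 6]{CB03}.

\begin{proof}[Proof of Lemma \ref{nil}]
For a point of $\cN_n$, put $K_0=0$ and let $K_{j+1}/K_j$ be the common kernel of the matrices on $\CC^n/K_j$. This gives positive integers $d_j=\dim K_j/K_{j-1}$, $1\le j\le s$, with sum $n$. Put $d_{s+1}=0$, and let $\cN(d_1,\dots,d_s)$ be the corresponding stratum.

Let $n'=n-d_1$. The subspace $K_1$ depends on $d_1n'$ parameters. After fixing it and a complement, we can write
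\[x_a=\begin{pmatrix}0&\xi_a\\0&x_a'\end{pmatrix},\qquad y_a=\begin{pmatrix}0&\eta_a\\0&y'_a\end{pmatrix},\qquad (x',y')\in\cN(d_2,\dots,d_s).\]
The remaining equation is $\sum_a(\xi_ay_a'-\eta_ax'_a)=0$. Its left side is linear in $(\xi,\eta)$. It ranges over all maps $\CC^{n'}\to K_1$ that kill the common kernel of $(x',y')$, so the equation imposes $d_1(n'-d_2)$ independent conditions. Therefore
\[\dim\cN(d_1,\dots,d_s)\le\dim\cN(d_2,\dots,d_s)+2gd_1n'+d_1d_2.\]
By induction the stratum has dimension at most
\[2g\sum_{i<j}d_id_j+\sum_jd_jd_{j+1}=gn^2-(g-1)\sum_jd_j^2-\sum_j\bigl(d_j^2-d_jd_{j+1}\bigr).\]
The last sum equals $\frac12\bigl(d_1^2+d_s^2+\sum_{j<s}(d_j-d_{j+1})^2\bigr)$, so it is at least $1$. Also $\sum d_j^2\ge n$. We obtain the bound $gn^2-(g-1)n-1$, which is the one stated.
\end{proof}

\section{Poisson traces in a smoothing}\label{sec smoothing}
This section does not involve quivers. Let $S\subset\Spec\CC[t]$ be an open neighbourhood of $0$. Let $\cX$ be an affine scheme of finite type over $S$ with a $\CC[S]$-linear Poisson bracket. Let $\cY\to S$ be smooth of relative dimension $d$, with a relative symplectic form. Finally, let $\rho:\cY\to\cX$ be a projective Poisson morphism over $S$ that is an isomorphism over $S\setminus\{0\}$.

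\begin{theorem}\label{torsion}
Let $\cL\subset\cX_0$ be a closed Poisson subscheme that is smooth, connected and symplectic. Suppose that
\[2\dim\rho^{-1}(z)<d-\dim\cL\]
for some $z\in\cL$. Then the $t$-power torsion submodule of $\HP_0(\cX)$ maps onto $\HP_0(\cL)$ under restriction.
\end{theorem}

The proof uses the $D$-module of \cite{ES10}. The idea of comparing it with the direct image from $\cY$ along a smoothing comes from \cite[Section 6]{ES18}; see also \cite{PS}.

\subsection{The Etingof--Schedler module}
Choose a closed embedding $\cX\subset E\times S$ over $S$, with $E$ an affine space. Let $D$ be the algebra of differential operators on $E$. The algebra $D_S=D\otimes\CC[S]$ is Noetherian. The right $D_S$-module
\[K=\CC[\cX]\otimes_{\CC[E\times S]}D_S\]
consists of the $\CC[S]$-linear differential operators from $\CC[E\times S]$ to $\CC[\cX]$. Composition with the derivation $\xi_f=\{f,-\}$ is a $D_S$-linear endomorphism of $K$. Define the cyclic module
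\[M(\cX)=K\Big/\sum_{f\in\CC[\cX]}\xi_fK.\]
The same construction over a point gives right $D$-modules $M(\cX_0)$ and $M(\cL)$. Directly from the definition we have
\begin{equation}\label{coinv}
M(\cX)\otimes_D\CC[E]=\HP_0(\cX),\qquad M(\cL)\otimes_D\CC[E]=\HP_0(\cL),
\end{equation}
and there are surjections
\begin{equation}\label{surj}
M(\cX)\twoheadrightarrow M(\cX)/tM(\cX)=M(\cX_0)\twoheadrightarrow M(\cL).
\end{equation}

Now consider the relative de Rham complex of the transfer module for $\cY\to E\times S$. Its terms are
\[C^j=\Omega^{d+j}_{\cY/S}\otimes_{\CC[E\times S]}D_S,\qquad -d\le j\le0,\]
and its differential is right $D_S$-linear. Put $P=\mathbb{H}^0(\cY,C^\bullet)$. The complex $C^\bullet/tC^\bullet$ computes the $D$-module direct image of the canonical sheaf of $\cY_0$ under $\cY_0\to E$. Let $P_0$ be the zeroth cohomology of that direct image.

\begin{lemma}\label{compare}
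\leavevmode
\begin{enumerate}
\item $P$ is finitely generated over $D_S$, and $P/tP$ embeds in $P_0$.
\item $P[t^{-1}]\cong M(\cX)[t^{-1}]$.
\item $M(\cL)$ is the direct image of the canonical sheaf of $\cL$ under $\cL\subset E$. In particular it is simple.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Since $D_S$ is free over $\CC[E\times S]$,
\[H^i(\cY,C^j)=H^i(\cY,\Omega^{d+j}_{\cY/S})\otimes_{\CC[E\times S]}D_S.\]
These modules are finitely generated because $\cY\to E\times S$ is proper. By the hypercohomology spectral sequence, so is $P$. Multiplication by $t$ is injective on $C^\bullet$, and the resulting long exact sequence gives the embedding.

(2) Invert $t$. Then $\cY=\cX$ is affine, so $P$ is the cokernel of $C^{-1}\to C^0$ on global sections. If $\omega$ is the relative symplectic form, then $C^0=\omega^{d/2}\otimes K$. The closed forms $df\wedge\omega^{d/2-1}$ generate $\Omega^{d-1}_{\cY/S}$ as a module over functions. The differential sends $(df\wedge\omega^{d/2-1})\otimes k$ to a fixed nonzero multiple of $\omega^{d/2}\otimes\xi_fk$. So the cokernel is $M(\cX)$.

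(3) The computation in (2) applies equally to $\cL$. Simplicity follows from Kashiwara's equivalence, as $\cL$ is closed, smooth and connected.
\end{proof}

\subsection{Torsion}
\begin{lemma}\label{absent}
Under the hypothesis of Theorem \ref{torsion}, $M(\cL)$ is not a subquotient of $P_0$.
\end{lemma}
\begin{proof}
Put $l=\dim\cL$. Under the Riemann--Hilbert correspondence, $M(\cL)$ becomes $\CC_\cL[l]$, and $P_0$ becomes the zeroth perverse cohomology of $R\rho_*\CC_{\cY_0}[d]$. By the decomposition theorem \cite{BBD}, this complex is a direct sum of shifts of simple perverse sheaves. If $M(\cL)$ were a subquotient of $P_0$, then $\CC_\cL[l]$ would be a summand. Taking the stalk at $z$ in degree $-l$ would give $H^{d-l}(\rho^{-1}(z))\neq0$. This contradicts $2\dim\rho^{-1}(z)<d-l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torsion}]
Let $J$ be the $t$-power torsion submodule of $M(\cX)$, and put $M'=M(\cX)/J$. Let $P'$ be the quotient of $P$ by its $t$-power torsion. By Lemma \ref{compare}, $M'$ and $P'$ are finitely generated submodules of $M(\cX)[t^{-1}]$, and each generates it after inverting $t$. After multiplying $P'$ by a power of $t$, we therefore have
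\[t^cP'\subset tM'\subset M'\subset P'\]
for some $c\geq1$. So $M'/tM'$ is a subquotient of $P'/t^cP'$. The latter is an iterated extension of copies of $P'/tP'$, which is a subquotient of $P_0$. By Lemma \ref{absent}, the simple module $M(\cL)$ is not a quotient of $M'/tM'$.

It follows that the surjection \eqref{surj} is nonzero on $J$. By simplicity it maps $J$ onto $M(\cL)$. Apply the right exact functor $-\otimes_D\CC[E]$. By \eqref{coinv}, the composite
\[J\otimes_D\CC[E]\longrightarrow\HP_0(\cX)\longrightarrow\HP_0(\cL)\]
is surjective. Every element in the image of the first map is killed by a power of $t$.
\end{proof}

\begin{corollary}\label{jump}
In the setting of Theorem \ref{torsion}, suppose that $\HP_0(\cX)$ is finitely generated over $\CC[S]$. Then for general $s\in S$,
\[\dim\HP_0(\cX_0)\ge b(\cY_s)+b(\cL).\]
\end{corollary}
\begin{proof}
Since $\CC[S]$ is a principal ideal domain, $\HP_0(\cX)$ is the direct sum of a free module and its torsion submodule $H$. The fibre at a general $s$ is $\HP_0(\cY_s)$, so the free part has rank $b(\cY_s)$ by \eqref{smooth}. Thus $\dim\HP_0(\cX_0)=b(\cY_s)+\dim H/tH$. By Theorem \ref{torsion}, $H/tH$ maps onto $\HP_0(\cL)$, which has dimension $b(\cL)$.
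\end{proof}

\section{Poisson traces via subgeneric deformations}\label{sec subgeneric}
From now on $Q$ has no loops.

\subsection{The smallest leaf}
Suppose that Assumption \ref{ass} holds. Let $\beta$ be an indivisible positive root of $Q$ with $(\beta,\beta)<0$, so that $p(\beta)\ge2$. Let $N$ be the largest integer for which
\[\gamma=\tilde v-N\beta\]
is a root of $Q^\infty$, and suppose that $N\ge2$. The root $\gamma$ is positive since $\gamma_\infty=1$.

Choose $\lambda\in\ZZ^{Q_0}$ with $\lambda\cdot\beta=0$, such that $\lambda\cdot u\neq0$ for every integer vector $0\le u\le v$ that is not a multiple of $\beta$. Such a parameter is subgeneric in the sense of \cite[Section 4]{Wu}. An integer vector between $0$ and $\tilde v$ that is orthogonal to $\tilde\lambda$ has the form $k\beta$ or $\tilde v-k\beta$ with $k\geq0$.

\begin{lemma}\label{leaf}
The points of type $(\gamma,1;\beta,N)$ form a closed leaf $\cL$ of $\M^0_\lambda(v,w)$. It is not relevant, and
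\[b(\cL)=\mult(\beta)\,m_w(v-N\beta)>0.\]
\end{lemma}
\begin{proof}
Neither $\beta$ nor $\gamma$ is a sum of two or more positive roots orthogonal to $\tilde\lambda$. For $\beta$ this follows from indivisibility. For $\gamma$, one summand would be $\tilde v-k\beta$ with $k>N$. By Theorem \ref{CB}(1), both vectors lie in $\Sigma_{\tilde\lambda}$, and every representation with either dimension vector is simple. So $\cL$ is nonempty. It is not relevant by Proposition \ref{relevance}(1).

We claim that $\cL$ has minimal dimension among all leaves. Any type has $v^0=\tilde v-k\beta$ with $k\le N$, and its other vectors are multiples of $\beta$. If $k<N$, then $v^0\in\Sigma_{\tilde\lambda}$ gives
\[p(v^0)>p(\gamma)+(N-k)p(\beta)\ge p(\gamma)+p(\beta).\]
If $k=N$, then some $j\beta$ with $j\ge1$ occurs in the type, and $p(j\beta)\ge p(\beta)$. The dimension formula in Theorem \ref{slice} now proves the claim. The boundary of a leaf is a union of leaves of smaller dimension, so $\cL$ is closed.

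The rule $(S_0,S_1)\mapsto S_0\oplus S_1^{\oplus N}$ defines a bijective morphism
\[\M^0_\lambda(v-N\beta,w)\times\M^0_\lambda(\beta,0)\longrightarrow\cL.\]
Both sides are irreducible and $\cL$ is smooth, so it is an isomorphism by Zariski's main theorem. Since all representations of dimension $\gamma$ are simple, the first factor equals $\M_\lambda^\theta(v-N\beta,w)$. Both factors are smooth and affine, so neither has cohomology in degrees above its complex dimension. The K\"unneth formula and Theorem \ref{betti} give the value of $b(\cL)$ and its positivity.
\end{proof}

\begin{theorem}\label{bound}
Let $Q$ have no loops, and let $\tilde v\in\Sigma_0$. Let $\beta$ be an indivisible positive root of $Q$ with $(\beta,\beta)<0$. Suppose that the largest $N$ for which $\tilde v-N\beta$ is a root is at least $2$. Then
\[\dim\HP_0(\M_0^0(v,w))-b(\M^\theta_0(v,w))\ \ge\ \mult(\beta)\,m_w(v-N\beta)\ >\ 0.\]
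\end{theorem}
\begin{proof}
Take $\lambda$ and $\cL$ as above. The parameter $\lambda+t(1,\dots,1)$ is generic for all but finitely many $t$. Remove the nonzero exceptional values from the $t$-line and call the result $S$. Let $\cY\to\cX$ be the pullback of $\M^\theta_\fp(v,w)\to\M^0_\fp(v,w)$ to $S$.

This family is of the kind considered in Section \ref{sec smoothing}, with $\cX_0=\M_\lambda^0(v,w)$. By Lemma \ref{leaf}, $\cL$ satisfies the hypothesis of Theorem \ref{torsion}. The module $\HP_0(\cX)$ is a base change of the one in Lemma \ref{family}, so it is finitely generated. Lemma \ref{family}, Corollary \ref{jump} and Theorem \ref{betti}(1) give
\[\dim\HP_0(\M_0^0(v,w))\ge\dim\HP_0(\M_\lambda^0(v,w))\ge b(\M_0^\theta(v,w))+b(\cL).\]
The last term was computed in Lemma \ref{leaf}.
\end{proof}

\subsection{Examples}
\begin{corollary}\label{wild}
Let $Q$ be wild and without loops. For every $w\neq0$, Theorem \ref{bound} applies to infinitely many $v$. As $v$ and $w$ vary, the lower bound it gives is unbounded.
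\end{corollary}
\begin{proof}
The Cartan matrix of $Q$ is of indefinite type. By \cite[Theorem 4.3]{Kac}, the open cone of real vectors $\beta$ with $\beta_i>0$ and $(\beta,\alpha_i)<0$ for all $i$ is nonempty. Since $Q$ has at least two vertices, the cone contains infinitely many indivisible integer vectors. Each is a root by \cite[Theorem 5.4]{Kac}, and each has $(\beta,\beta)<0$.

For such a $\beta$, any $w\ne0$ and any $N\ge2$, put $v=N\beta$. Then $\tilde v\in\Sigma_0$ by Lemma \ref{sigma}(2). The vector $\tilde v-N\beta=\alpha_\infty$ is a root, and subtracting a larger multiple of $\beta$ produces coordinates of both signs. This proves the first assertion.

For the second, fix $k\geq1$ and adjacent vertices $i,j$, and put $u=k(\alpha_i+\alpha_j)$. Choose $\beta$ as above with some coordinate larger than $k$. Take $v=u+2\beta$ and $w=2v$. By Lemma \ref{sigma}(1), both $\tilde v$ and $\alpha_\infty+u$ lie in $\Sigma_0$. Since $u-\beta$ has a negative coordinate, $N=2$.

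The irreducible module with highest weight $\Lambda_w$ is the quotient of $U(\mathfrak n_-)$ by the left ideal generated by the powers $f_l^{w_l+1}$ of the Chevalley generators \cite[Corollary 10.4]{Kac}. As $w\ge u$, we get $m_w(u)=\dim U(\mathfrak n_-)_{-u}$. This space contains the independent monomials $f_i^c[f_i,f_j]^{k-c}f_j^c$ for $0\le c\le k$. So the lower bound is at least $k+1$.
\end{proof}

\begin{example}
Let $Q$ have two vertices joined by three arrows. Take $\beta=(1,1)$, $v=(2,2)$ and $w=(1,0)$, so that the resolution has dimension $12$. The Serre relations have total degree $5$. Hence $m_w(v)$ counts the words with two letters $f_1$ and two letters $f_2$ that end neither in $f_2$ nor in $f_1^2$. These are $f_1f_2f_2f_1$ and $f_2f_1f_2f_1$. Thus
\[\dim H^{12}(\M_0^\theta(v,w))=2,\qquad\dim\HP_0(\M^0_0(v,w))\ge3.\]
\end{example}

In the next example, a leaf that is not relevant appears only after deformation. Let $Q$ be the quiver
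\[1\rightrightarrows2\longrightarrow3\rightrightarrows4,\]
and put $\beta=(1,1,1,1)$, $v=2\beta$ and $w=(6,6,6,6)$.

\begin{proposition}\label{all relevant}
For these data, $\M_0^\theta(v,w)\to\M_0^0(v,w)$ is a counterexample to Conjecture \ref{conj}. Every leaf of $\M^0_0(v,w)$ is relevant, and there is a contracting $\CC^*$-action for which the symplectic form has weight one.
\end{proposition}
\begin{proof}
Lemma \ref{sigma}(1) gives $\tilde v\in\Sigma_0$. We have $(\beta,\alpha_i)\le0$ for all $i$, so $\beta$ is a root, and $(\beta,\beta)=-2$. Theorem \ref{bound} applies with $N=2$.

Let $(v^0,1;v^1,n_1;\dots;v^k,n_k)$ be a type at $\lambda=0$, and let $i\ge1$. Clearly $n_i\le2$. Write $v^0=\alpha_\infty+u$, where $0\le u\le v$. Then
\[r_i=w\cdot v^i-(u,v^i)\ge(w-2v)\cdot v^i\ge2\ge n_i.\]
Suppose that $n_i=2$. Then $v^i\le\beta$ and $v^i\in\Sigma_0$. But $\beta\notin\Sigma_0$, because $p(\beta)=2$ and $\beta$ is the sum of the roots $(1,1,0,0)$ and $(0,0,1,1)$, each with $p=1$. So $v^i$ is the indicator vector of a proper interval of vertices, and $p(v^i)\le1$. By Proposition \ref{relevance}(2), the leaf is relevant.

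Finally, let $\CC^*$ scale $R^*$ and fix $R$. The symplectic form has weight one. The functions of weight zero on $\M_0^0(v,w)$ come from $\CC[R]^G$. This algebra is $\CC$, since $Q^\infty$ has no oriented cycles. So the action is contracting.
\end{proof}

\subsection{Quantizations}
Quantum Hamiltonian reduction of the differential operators on $R$ gives a $\CC[\fp]$-algebra $\cA_\fp$, filtered by order, with specializations $\cA_\lambda$. When $\mu$ is flat, its associated graded Poisson algebra is $\CC[\M^0_\fp(v,w)]$; see \cite[Section 2.2]{BL}. Etingof and Schedler also expected that, in the presence of a symplectic resolution, all Poisson traces lift to traces on quantizations \cite[Section 1.3]{ES14}. This fails as well.

\begin{corollary}\label{quantum}
Under the hypotheses of Theorem \ref{bound}, all $\lambda$ in a dense Zariski open subset of $\fp$ satisfy
\[\dim\cA_\lambda/[\cA_\lambda,\cA_\lambda]\le m_w(v)<\dim\HP_0(\M_0^0(v,w)).\]
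\end{corollary}
\begin{proof}
Let $\cA_\hbar$ be the Rees algebra of $\cA_\fp$, and put $H=\cA_\hbar/\hbar^{-1}[\cA_\hbar,\cA_\hbar]$. This is a nonnegatively graded $\CC[\fp][\hbar]$-module with $H/\hbar H=\HP_0(\M^0_\fp(v,w))$. It is finitely generated by Lemma \ref{family} and the graded Nakayama lemma.

For generic $\lambda$, the fibre of $H$ at $(\lambda,0)$ has dimension $m_w(v)$, by \eqref{smooth} and Theorem \ref{betti}(1). So the locus in $\fp\times\CC$ where the fibre has dimension at most $m_w(v)$ is open, nonempty and stable under scaling. It therefore meets $\fp\times\{1\}$ in a dense open set. The fibre at $(\lambda,1)$ is $\cA_\lambda/[\cA_\lambda,\cA_\lambda]$. The strict inequality is Theorem \ref{bound}.
\end{proof}

\begin{remark}
Dynkin and extended Dynkin quivers have no roots with $(\beta,\beta)<0$, so Theorem \ref{bound} says nothing about them. We also do not decide Conjecture \ref{conj} for resolutions that have both a contracting action of weight one and a Hamiltonian torus action with finitely many fixed points.
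\end{remark}

\end{document}
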